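\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Th}{\widehat{\mathcal T}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Te}{Teichm\"uller }

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Convex hulls in Teichm\"uller space]{Half-plane differentials and convex hulls\\ of finite sets in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the \Te space of a surface of sufficiently large complexity is the convex hull, in the \Te metric, of finitely many points. The diameter of this finite set can be made to tend to zero as the complexity grows. This settles, in large complexity, the finite-set form of a question that Masur asked for three points. It follows that every convex function on such a \Te space is constant, and that some convex cocompact groups preserve no proper closed convex set. The geodesics in the proof are assembled from meromorphic quadratic differentials whose horizontal and vertical measures are prescribed independently.
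\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures. Any two points of its \Te space $\T(S)$ are joined by a unique geodesic of the \Te metric. A subset is \emph{convex} if it contains the geodesic segment between any two of its points, and the \emph{convex hull} $\conv(F)$ is the smallest convex set containing $F$.

When $3g-3+n=1$ the space $\T(S)$ is the hyperbolic plane, and hulls of finite sets are compact. In higher dimensions the metric is not negatively curved, by the work of Masur \cite{Mas75}. Lenzhen--Rafi \cite{LR} proved that balls are nevertheless uniformly quasi-convex, while Fortier Bourque--Rafi \cite{FBR} constructed balls that are not convex. The latter paper records the following question of Masur: can the convex hull of three points be all of $\T(S)$? Quasi-convexity does not decide this, since forming a hull takes infinitely many steps and the errors may accumulate. To our knowledge it was not known whether the hull of a bounded set is always bounded.

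\subsection*{Hulls of finite sets} Our main result is:

\begin{thm}\label{thm1}
For every $\epsilon>0$ there is a number $\xi_0$ with the following property. If $3g-3+n\geq \xi_0$, then there is a finite set $F\subset\T(S)$ of diameter less than $\epsilon$ such that
\[
\conv(F)=\T(S).
\]
This equality persists when the points of $F$ are moved slightly.
\end{thm}

\noindent\textit{Remark.} We do not compute $\xi_0$, and we do not control the number of points in $F$. Masur's question for exactly three points remains open, as does the case of surfaces of small complexity.

\subsection*{Convex functions and convex cores} The Weil--Petersson metric admits convex exhaustion functions, and Wolpert \cite{Wol} used them to give a proof of Nielsen realization. Theorem \ref{thm1} rules out any analogue for the \Te metric. It also shows that the convex cocompact groups of Farb--Mosher \cite{FMo}, which are defined using quasi-convexity, need not have convex cores.

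\begin{thm}\label{thm2}
Suppose that $3g-3+n$ is sufficiently large.
\begin{itemize}
\item[(a)] Every function $\T(S)\to\R$ with convex sublevel sets is bounded above. Every function that is convex along \Te geodesics is constant.
\item[(b)] For each $X\in\T(S)$, all sufficiently large balls centered at $X$ are non-convex.
\item[(c)] There is a free convex cocompact subgroup of the mapping class group whose only non-empty invariant closed convex set is $\T(S)$.
\end{itemize}
\end{thm}

\subsection*{Prescribing foliations on the pieces} Gardiner--Masur \cite{GM} showed that the horizontal and vertical foliations of a quadratic differential can be prescribed independently. Dias--Gupta--Trnkova \cite{DGT} extended this to meromorphic differentials. Their method is to realize the pair of foliations separately on a core and on model ends at the poles, and then to assemble the singular-flat pieces. They also compare a pole of higher order with a pole of order two by exchanging one model end for another.

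We use both ideas, though not their theorems. In \S3, an exchange of ends turns Strebel's differentials into differentials with a triple pole that consist of one half-plane. These are a special case of the differentials of Gupta--Wolf \cite{GW16,GW19}, and shearing does not change them. Keeping their vertical measures and adding small horizontal measures produces pieces that move slowly along arcs of \emph{small circles}. In \S4 we assemble many such pieces, together with one piece that moves at unit speed, into a \Te geodesic. The gluing is a simple case of the plumbing in \cite{BCGGM}.

The key step is Lemma \ref{grow}. With enough pieces, their combined bending outweighs the motion of the fast piece, so that every boundary point of a certain $\ell^4$-ball lies between two interior points. Such a ball grows inside any convex set containing it. In \S5 we use two such balls to show that the convex set is invariant under the pure mapping class group.

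\section{Preliminaries}

\subsection{Quadratic differentials and geodesics}

We treat punctures as marked points. For $\tau\in\HH$ let $A_\tau:\C\to\C$ be the real-linear map with $A_\tau(1)=1$ and $A_\tau(i)=\tau$. It acts on surfaces with a quadratic differential by post-composition with natural coordinates. If $q\neq0$ has at most simple poles, all at marked points, then $\tau\mapsto A_\tau(X,q)$ is a holomorphic map $\HH\to\T(S)$ taking hyperbolic geodesics to \Te geodesics. Every geodesic arises in this way. By Teichm\"uller's theorem, the exponential map at $X$ is a homeomorphism from the space of such differentials onto $\T(S)$.

\begin{lem}\label{easy}
\textup{(a)} Every neighborhood of $X\in\T(S)$ contains a finite set whose hull contains a neighborhood of $X$. The latter neighborhood can be kept fixed when the finite set is moved slightly.

\textup{(b)} If $O\subset\T(S)$ is non-empty, open and invariant under the pure mapping class group, then $\conv(O)=\T(S)$.
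\end{lem}

\begin{proof}
(a) Regard $\T(S)$ as a bounded domain. By Cauchy's estimates for the maps above, a geodesic segment of size $h$ near $X$ is within $O(h^2)$ of the affinely parametrized Euclidean segment. Take a regular Euclidean simplex of size $h$ centered at $X$. Coning off its vertices successively by geodesics gives a continuous map from the simplex into the hull of its vertices, which moves points by $O(h^2)$. For small $h$, Brouwer's theorem shows that the image contains a neighborhood of $X$. The same holds after a small change of the vertices.

(b) Let $O_1$ be the union of the segments with both endpoints in $O$. It is open, because dilations in exponential coordinates are homeomorphisms. It is dense, because the \Te flow on moduli space is ergodic for a measure of full support \cite{Mas82,Vee}, so that almost every geodesic meets $O$ in both directions. Given $X$, the geodesic symmetry at $X$ is a homeomorphism. Hence some point of $O_1$ has its mirror image in $O_1$, and $X\in\conv(O)$.
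\end{proof}

\subsection{Framings and plumbing}

\begin{defn}[Framed surfaces]
Let $R$ be a surface of hyperbolic type with a distinguished marked point, its \emph{root}. A \emph{framing} is a non-zero cotangent vector at the root. Let $\Th(R)$ be the universal cover of the bundle of framings over $\T(R)$. For $b\in\Th(R)$ and $s\in\C$, we write $b+s$ for the result of multiplying the framing by $e^s$.
\end{defn}

\begin{defn}[Normal coordinates]
At a simple pole of $q$ there is a unique local coordinate $z$ with $q=dz^2/z$. At a triple pole there is a unique local coordinate $w$ with $q=dw^2/w^3$. We call these \emph{normal coordinates}. Putting $z=\zeta^2/4$, or $w=4/\zeta^2$, identifies a neighborhood of the pole with the tip, or with the end, of the flat cone $(\C,d\zeta^2)/\pm1$.
\end{defn}

If $q$ has a simple or triple pole at the root, then the differential of its normal coordinate is a framing. We denote the resulting point of $\Th(R)$ by $[q]$. It is defined up to $2\pi i\mathbb Z$; we always choose a lift and then follow it continuously.

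\begin{defn}[Gluing data]
Let $N$ be a nodal surface obtained from $S$ by pinching disjoint separating curves, with components $R_v$ and set of nodes $E$. A \emph{gluing datum} at a node $e$ is a non-zero element $\omega_e$ of the tensor product of the two cotangent lines at $e$. Let $L(N)$ be the universal cover of the bundle of gluing data over $\prod_v\T(R_v)$. For $x\in L(N)$ and $m\in\C^E$, the point $x+m$ is obtained by multiplying each $\omega_e$ by $e^{m_e}$.
\end{defn}

Choose local coordinates $z_e,w_e$ on the two sides of each node, holomorphically over an open subset of $\prod_v\T(R_v)$, and write $\omega_e=e^{s_e}dz_e\otimes dw_e$. When all $\operatorname{Re}s_e$ are large, the identifications $z_ew_e=e^{-s_e}$ produce a point $\Pi(x)\in\T(S)$. We call $\Pi$ a \emph{plumbing chart}. Over a relatively compact set, and for large $\operatorname{Re}s_e$, it is an open embedding. More precisely, the base coordinates and the numbers $t_e=e^{-s_e}$ are holomorphic coordinates on the universal deformation of the nodal surface; see \cite{HK}.

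From now on $m\in\R^E$, and ``$m$ is large'' means that all its entries are large.

\begin{lem}\label{plumb}
Let $x$ vary in a compact subset of $L(N)$ over which $\Pi$ is defined. Let $z'_e,w'_e$ be other local coordinates, taken from a compact family, with $dz'_e\otimes dw'_e=\omega_e$. Then the surface glued by $z'_ew'_e=e^{-m_e}$ is $\Pi(x+m+o(1))$, uniformly as $m$ becomes large.
\end{lem}

\begin{proof}
The identifications $z'_ew'_e=t'_e$ define a family of stable curves over a polydisk. It is pulled back from the universal deformation by a holomorphic map. Under this map $t_e$ pulls back to $t'_e$ times a unit, whose value at the origin is $e^{-s_e}$ by the condition on differentials. Cauchy's estimates give the claim, uniformly over compact families.
\end{proof}

\section{Half-plane differentials}

Fix a rooted surface $R$. We recall Strebel's theorem \cite{Str}, in the form given in \cite{Har,Loo}. Consider marked metric ribbon graphs in $R$ that have one face, containing the root, and have the other marked points as vertices. Unmarked vertices have valence at least three. Attaching a semi-infinite cylinder along the face defines a homeomorphism from the space of these graphs to $\T(R)\times\R_+$. The second coordinate is the perimeter $\ell$.

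Let $\mathcal A$ be the space of such graphs together with a base point in the universal cover of the boundary circle of the face. It is a connected manifold of the same real dimension as $\Th(R)$.

\subsection*{Exchanging the end}
Take the closed upper half-plane with coordinate $\zeta$, and identify $\zeta$ with $-\zeta$ for real $|\zeta|\geq\ell/2$. The result is a punctured disk, whose boundary is a circle of length $\ell$ with base point $\pm\ell/2$. Attach it to the graph in place of the cylinder, matching base points. Then $d\zeta^2$ defines a differential $q$ with a triple pole at the root and at most simple poles at the other marked points. We call $q$ a \emph{half-plane differential}. Its critical graph is the given graph with an infinite ray attached at the base point.

The following is a variant of the results of \cite{GW16,GW19}. We include a proof, since we need marked points and continuity.

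\begin{prop}\label{half}
The map $\mathcal A\to\Th(R)$ given by $q\mapsto[q]$ is a homeomorphism. The differential $q$ depends continuously on $[q]$.
\end{prop}

\begin{proof}
The new end is uniformized by $\zeta=(\ell/2)\sin(\theta/2)$, with $\theta\in\HH/2\pi\mathbb Z$. This formula defines a quasisymmetric map of the boundary circle. So there is a quasiconformal map from the cylinder to the new end that preserves boundary length and base point, and is conformal near the puncture. Up to scaling, one map serves for all graphs. The new surface is thus obtained from Strebel's surface by a fixed Beltrami coefficient in the cylinder.

It follows that $[q]$ and $q$ vary continuously, and that the two surfaces are a bounded distance apart in $\T(R)$. Our map commutes with scaling and with mapping classes, including the twist about the root. Modulo these proper actions, both spaces are circle bundles over moduli space. Hence the map is proper. By invariance of domain it remains to prove injectivity.

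Let $q,q'$ be half-plane differentials on the same framed surface. Then $\psi=q'-q$ has at most a double pole at the root; let $c$ be its coefficient. In the half-plane of $q$ we have $\psi=f(\zeta)d\zeta^2$, with $f=4c\zeta^{-2}+O(\zeta^{-4})$ at infinity. By Cauchy's theorem the integral of $f$ over each horizontal line is zero. Integrating over the portions of these lines outside a large half-disk gives
\[
\lim_{\rho\to\infty}\int_{|\zeta|<\rho}\psi\,\frac{\bar q}{|q|}
=-\lim_{\rho\to\infty}\int_0^\rho \frac{8c\sqrt{\rho^2-h^2}}{\rho^2}\,dh=-2\pi c .
\]
The same formula holds for $q'$. The two exhaustions differ by sets on which $\int|\psi|\to0$, since the framings agree. Subtracting and taking real parts, we obtain
\[
\int\big(|q|+|q'|\big)\big(1-\cos\arg(q'/q)\big)=0 .
\]
So $q'/q$ is a positive constant, and it equals $1$ at the root.
\end{proof}

The combinatorial types of the critical graph divide $\Th(R)$ into a locally finite collection of \emph{cells}. Each is parametrized by the lengths $x_a$ of the finite edges, and is invariant under real translations $b\mapsto b+s$. In an \emph{open cell}, that is, a cell of full dimension, all unmarked vertices are trivalent. All marked points other than the root are then univalent, so they are simple poles.

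\subsection*{Adding horizontal measures}
Let $b\in\Th(R)$, and let $\eta=(\eta_a)$ be small complex numbers indexed by the finite edges of its graph. Each edge $a$ corresponds to two intervals in $[-\ell/2,\ell/2]$. Let $P_\eta:\R\to\C$ be the continuous function with slope $\eta_a/x_a$ on these intervals and with $P_\eta(-\ell/2)=-P_\eta(\ell/2)$. Outside $[-\ell/2,\ell/2]$ we take it to be odd, and to decay linearly to zero over an interval of length $\ell$.

Replace the half-plane by the region above the broken line $\xi\mapsto\xi+P_\eta(\xi)$, and glue the boundary in the same pattern. Call the resulting differential $q(b,\eta)$, and put
\[
\Phi(b,\eta)=[q(b,\eta)].
\]
The edge $a$ now has holonomy $x_a+\eta_a$. For real $y$ we have
\begin{equation}\label{shear}
A_\tau\,q(b,iy)=q(b,\tau y).
\end{equation}
In particular, $A_\tau$ fixes every half-plane differential.

The edges of the graph of $b$ persist for $b'$ near $b$. So $q(b',\eta)$ is defined too, with slope zero on any new edges. For a cut-off function $\chi$, the map $\xi+ih\mapsto\xi+ih+\chi(h)P_\eta(\xi)$ is quasiconformal and is the identity near the root. Its Beltrami coefficient is holomorphic in $\eta$. Hence $q(b',\eta)$ and $\Phi(b',\eta)$ are jointly continuous, and are holomorphic in $\eta$. Their derivatives in $\eta$ are then jointly continuous as well.

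\begin{lem}\label{cells}
Each cell is a real-analytic submanifold of $\Th(R)$, with the edge lengths as coordinates.
\end{lem}

\begin{proof}
For real $\eta$, the map $\eta\mapsto\Phi(b,\eta)$ parametrizes the cell. We must show that it is an immersion. Suppose that a real variation of the lengths fixes the framed surface to first order. The derivative of $q$ is then a differential $\psi$ on this surface, with at most a double pole at the root. Its order is at least $j-1$ at an unmarked zero of $q$ of order $j$, and at least that of $q$ at the other marked points. So $\psi/\sqrt q$ is a holomorphic $1$-form on the canonical double cover. Its periods are real, since they are combinations of derivatives of edge lengths. Therefore $\psi=0$, and the variation is zero.
\end{proof}

\section{Convex sets near a nodal surface}

\subsection{Assembling geodesics}

\begin{defn}[Models]
A \emph{model} on $N$ consists of a choice of \emph{top} component, together with a complex structure and a quadratic differential on every component. On each component other than the top, the node leading towards the top is the root, and the differential has a triple pole there. At every other preimage of a node it has a simple pole. Apart from these, the only poles allowed are simple poles at marked points of $S$.

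The \emph{position} of the model is the point of $L(N)$ with gluing data $dz\otimes dw$, where $z,w$ are the normal coordinates at the node.
\end{defn}

Given a large $m$, multiply the differential on each component by $\exp(-\sum m_e)$, summing over the nodes between it and the top. At each node, replace the tip of the cone on the upper side by the lower piece, identifying the two copies of $\C/\pm1$. This gives a point of $\T(S)$ with an integrable differential. In the original normal coordinates, the gluing is $zw=e^{-m_e}$.

The construction commutes with $A_\tau$. Therefore, if $p(\tau)$ is the position of the model after applying $A_\tau$, Lemma \ref{plumb} provides an actual \Te disk of the form
\begin{equation}\label{disk}
\tau\longmapsto\Pi\big(p(\tau)+m+o(1)\big),
\end{equation}
uniformly for $\tau$ in compact sets and over compact families of models.

\begin{defn}[Saturated sets]\label{sat}
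An open set $A\subset L(N)$ is \emph{saturated} if it contains every point $x$ for which the following data exist: a closed coordinate ball $D$ centered at $x$, a hyperbolic segment $[\tau_-,\tau_+]$ through $i$, and a continuous family of models indexed by $x'\in D$, with positions $p(x',\tau)$, such that
\begin{itemize}
\item[(i)] $|p(x',i)-x'|$ is less than the radius of $D$, for all $x'\in D$;
\item[(ii)] if $p(x',i)=x$, then $p(x',\tau_\pm)\in A$.
\end{itemize}
\end{defn}

\begin{lem}\label{transfer}
Let $W\subset L(N)$ be open and relatively compact, let $\Pi$ be a plumbing chart defined over $\overline W$, and put $C_m=\conv\Pi(W+m)$. There is a saturated set $A\supset W$ such that, for every compact $K\subset A$ and every plumbing chart $\Pi'$ defined over $K$,
\[
\Pi'(K+m)\subset C_m\qquad\text{for all large }m.
\]
\end{lem}

\begin{proof}
Let $A$ be the set of points with a neighborhood $O$ such that $\Pi'(O+m)\subset C_m$ for all large $m$. By Lemma \ref{plumb} this does not depend on the local chart $\Pi'$. The set $A$ is open, contains $W$, and has the stated property by compactness.

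Suppose we have data as in Definition \ref{sat}, and assemble the models with parameter $m$. Read in a plumbing chart and translated by $-m$, the assembled surfaces define a continuous map on $D$. By \eqref{disk} it converges uniformly to $p(\cdot,i)$. By (i) and Brouwer's theorem, its image contains a fixed neighborhood $O$ of $x$ for all large $m$.

If $O$ is small and $m$ is large, any preimage $x'$ of a point of $O$ is close to the compact set $\{p(\cdot,i)=x\}$. By (ii), the points $p(x',\tau_\pm)$ then lie in a fixed compact subset of $A$. So the assembled geodesic has both endpoints in $C_m$, and hence lies in $C_m$. Thus $x\in A$.
\end{proof}

\subsection{Clusters}\label{clusters}

Let $B$ be either a surface of genus two with only a root, or a sphere with a root and three further marked points. In both cases there are integrable differentials with a simple pole at the root.

\subsubsection*{Constants depending on $B$}
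The complement of the open cells in $\Th(B)$ is closed, has measure zero, and is invariant under real translations. By Fubini's theorem, there is a fiber of $\Th(B)\to\T(B)$ that meets it in a null set of directions. Near this fiber, identify $\Th(B)$ with the product of a ball and $\C$, so that the fiber is $\{0\}\times\C$ and $b\mapsto b+s$ translates the last coordinate. We use the Euclidean norm in these coordinates.

Choose a compact set $J\subset\R/2\pi\mathbb Z$ of relative measure at least $9/10$, consisting of directions in open cells. For all sufficiently small $r>0$, the points
\begin{equation}\label{good}
\beta+s,\qquad |\beta|\leq 2r,\quad \operatorname{Im}s\in J,
\end{equation}
lie in open cells. Fix such an $r$. Over the ball of radius $2r$, fix also a continuous family of integrable differentials with a simple pole at the root. We call their non-zero multiples \emph{top differentials}. They realize every framing.

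\begin{lem}\label{local}
There are constants $C_0,\delta_0>0$, depending only on these choices, such that the following hold for $\tau$ near $i$.
\begin{itemize}
\item[(a)] Every top differential satisfies $\big|[A_\tau q]-[q]\big|\leq C_0|\tau-i|$.
\item[(b)] If $b$ is of the form \eqref{good} and $|v|\leq\delta_0$, then there are $b'$ and a real vector $y$ with
\[
\big|\Phi(b',\tau y)-b-(\tau-i)v\big|\leq C_0|\tau-i|\,|v|^2 .
\]
Moreover, $\Phi(\cdot,iy)$ is a local homeomorphism at $b'$.
\end{itemize}
\end{lem}

\begin{proof}
Modulo real scaling and the twist about the root, both statements concern compact families. This gives (a), and gives uniformity in (b).

On an open cell, $\Phi(b',\eta)=G(x(b')+\eta)$, where $G$ is holomorphic and $x(b')$ is the vector of edge lengths. By Lemma \ref{cells}, $dG$ maps real vectors isomorphically onto the tangent space of $\Th(B)$. Choose a real $y$ with $dG_{x(b)}(y)=v$. The inverse function theorem gives a real $x'=x(b)+O(|v|)$ with $G(x'+iy)=b$, and also gives the last assertion. Now expand $G(x'+\tau y)$ about $\tau=i$.
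\end{proof}

Choose $t>0$ small, and then an integer $k\geq 7$, so that
\begin{equation}\label{tk}
8C_0^4t^4<\frac{t^{7/2}}{16}\Big(\frac r2\Big)^4,
\qquad \frac{16}{k}<\frac{t^{7/2}}{16}.
\end{equation}
The further smallness conditions on $t$, in Lemma \ref{grow}, involve only $r$, $C_0$ and $\delta_0$.

\begin{defn}[Cluster]
A \emph{cluster} is a sphere $Y$ with nodes $p_0,\dots,p_k$, together with copies of $B$ attached by their roots at $p_1,\dots,p_k$. These copies are its \emph{leaves}. The rest of the surface is attached at $p_0$.
\end{defn}

\subsubsection*{Coordinates on a cluster}
We place the points $p_j$ in $\C$, with three of them fixed. For each $l\in\{0,\dots,k\}$, the set of $Y$ having a framing at $p_l$ in an open cell is open and dense. So there are a point $Y_*$, a coordinate ball $V_Y$ about it, and constants $c_l$, such that $(Y,c_l\,dz|_{p_l})$ lies in an open cell for all $l$ and all $Y\in V_Y$. We call the corresponding half-plane differential the \emph{standard differential rooted at $p_l$}. Let $\kappa_{lj}(Y)$ be the derivative at $p_j$ of its normal coordinate. Shrinking $V_Y$, we may assume that each $\log\kappa_{lj}$ varies by less than $r$.

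For $1\leq j\leq k$, write the gluing datum at $p_j$ as the product of $dz$ and a framing of the leaf. This combines the leaf and its node into a point $b_j\in\Th(B)$. In any model,
\begin{equation}\label{leaf}
b_j=[q_j]+\log\kappa_j ,
\end{equation}
where $q_j$ is the differential on the leaf, and $\kappa_j$ is the derivative at $p_j$ of the normal coordinate on $Y$.

Given angles $\theta_1,\dots,\theta_k$, call a pair $(l,j)$ of distinct indices in $\{1,\dots,k\}$ \emph{good} if $\theta_j-\arg\kappa_{lj}(Y_*)\in J$, and \emph{bad} otherwise. By averaging over $\theta_j$, we can choose the angles so that
\begin{equation}\label{few}
\text{for each $j$, at most $k/10$ of the pairs $(l,j)$ are bad.}
\end{equation}
Write $b_j=\beta_j+i\theta_j$, and use $\beta=(\beta_1,\dots,\beta_k)$ as coordinates. Put $\|\beta\|^4=\sum_j|\beta_j|^4$.

\subsubsection*{Two nodal surfaces}
We shall use the following two configurations:
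\begin{itemize}
\item $N_1$ consists of one cluster attached to a rooted surface $R$, which remains hyperbolic when the root is forgotten;
\item $N_2$ consists of two clusters attached to a component $R_0$.
\end{itemize}
Components other than leaves are called \emph{inner}. We write points of $L(N)$ as $(\beta,u)$, where $u$ records the inner components and the nodes between them. Let $\Omega_\rho$ be the ball $\{\|\beta\|<\rho\}$ for $N_1$, and the product of two such balls for $N_2$.

Suppose a leaf is chosen as the top. Then $u$ determines half-plane differentials on the inner components, as follows. The adjacent sphere carries its standard differential. On each subsequent component, the framing is dictated by the gluing datum at its root and the normal coordinate on the preceding component. Proposition \ref{half} then supplies the differential. This procedure requires only that the nodes to be crossed are simple poles.

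For $N_1$ it works on the whole of $U:=V_Y\times\Th(R)$. For $N_2$, each new framing is a free gluing datum corrected by a function of the preceding components. So for a dense open set of $u$ with both spheres in $V_Y$, all three inner differentials lie in open cells, for each of the $2k$ choices of top leaf. In this case let $U$ be a coordinate ball in that set.

\subsection{Enlarging the leaves}

\begin{lem}\label{grow}
Let $A$ be saturated and $u\in U$. If $\overline{\Omega}_{r/2}\times\{u\}\subset A$, then $\Omega_r\times\{u\}\subset A$.
\end{lem}

\begin{proof}
We treat one cluster at a time, fixing the coordinates of the other if there is one. Since $A$ is open, it suffices to prove the following: if $r/2\leq\rho<r$, and $A$ contains $(\beta',u)$ whenever $\|\beta'\|<\rho$, then $A$ contains each $(\beta,u)$ with $\|\beta\|=\rho$.

\subsubsection*{Choosing the top}
At least $k/2$ indices $l$ satisfy $|\beta_l|^4\leq2\rho^4/k$. By \eqref{few}, the sum of $|\beta_j|^4$ over all bad pairs $(l,j)$ is at most $k\rho^4/10$. So for one of these indices $l$, the bad pairs $(l,j)$ contribute at most $\rho^4/5$. For this $l$,
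\begin{equation}\label{weight}
|\beta_l|^4\leq\frac{2\rho^4}{k},\qquad
\sum_{j:\,(l,j)\text{ good}}|\beta_j|^4\geq\frac{\rho^4}{2}.
\end{equation}

\subsubsection*{Choosing the model}
Take the $l$-th leaf as the top. Give the inner components the half-plane differentials determined by $u$. Give the top leaf the top differential that makes \eqref{leaf} hold.

If $(l,j)$ is good, then $b=b_j-\log\kappa_{lj}(Y)$ has the form \eqref{good}. Apply Lemma \ref{local}(b) to it with
\[
v=-i\lambda\beta_j,\qquad \lambda=t^{3/2},
\]
and give the $j$-th leaf the resulting differential $q(b',iy)$. Give every remaining leaf the half-plane differential that makes \eqref{leaf} hold.

This model has position $(\beta,u)$. Keeping the vectors $y$ fixed, we can extend it to a continuous family with $p(x',i)=x'$ for $x'$ near $(\beta,u)$. Here we use Proposition \ref{half} and the last assertion of Lemma \ref{local}.

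\subsubsection*{The endpoints}
Let $\tau_\pm=\pm\sin t+i\cos t$. The hyperbolic segment between them contains $i$, and $|\tau_\pm-i|\leq t$. Since $A_\tau$ fixes half-plane differentials, only $\beta_l$ and the $\beta_j$ with $(l,j)$ good change along the segment. Denote their values at the endpoints by $\beta^\pm_l$ and $\beta_j^\pm$.

For a good pair, \eqref{shear} and Lemma \ref{local}(b) give
\[
\big|\beta_j^\pm-\big(1-\lambda(1-\cos t)\mp i\lambda\sin t\big)\beta_j\big|\leq C_0t^4|\beta_j|^2 .
\]
The factor multiplying $\beta_j$ has squared modulus
\[
1-2\lambda(1-\lambda)(1-\cos t)=1-t^{7/2}+o(t^{7/2}).
\]
For small $t$ it follows that $|\beta_j^\pm|\leq(1-t^{7/2}/4)|\beta_j|$. For the top leaf, Lemma \ref{local}(a) gives $|\beta_l^\pm|^4\leq8|\beta_l|^4+8C_0^4t^4$. Summing, and using \eqref{weight} and \eqref{tk}, we get
\[
\|\beta^\pm\|^4\leq\rho^4-\frac{t^{7/2}}{8}\rho^4+\frac{16}{k}\rho^4+8C_0^4t^4<\rho^4 .
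\]
Both endpoints lie in $A$, and hence so does $(\beta,u)$.
\end{proof}

\subsection{Moving the inner components}

For a saturated set $A$, define
\[
\mathcal G=\{u\in U:\ \Omega_r\times\{u\}\subset A\}.
\]
By Lemma \ref{grow}, a point $u\in U$ lies in $\mathcal G$ as soon as $\overline\Omega_{r/2}\times\{u\}\subset A$. In particular, $\mathcal G$ is open.

Fix one leaf as the top. For $u\in U$, let $\Sigma_u$ be the set of nearby points whose inner differentials lie in the same cells as those of $u$. By Lemma \ref{cells} it is a submanifold. It is open for $N_2$. For $N_1$, its codimension is that of the cell of the differential on $R$.

\begin{lem}\label{push}
Suppose that $\mathcal G$ contains an open coordinate ball whose boundary passes through $u\in U$. Suppose also that the tangent hyperplane of the ball at $u$ is contained in $T_u\Sigma_u$. Then $u\in\mathcal G$.
\end{lem}

\begin{proof}
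For $u'$ near $u$, deform the inner differentials of $u'$ as in \S3, using parameters $\eta$ indexed by the edges present at $u$. Let $\Psi(u',\eta)$ be the resulting inner coordinates. Then $\Psi(u',0)=u'$, and $\Psi$ is holomorphic in $\eta$, with jointly continuous derivative. Every vector in $T_u\Sigma_u$ has the form $\partial_\eta\Psi(u,0)y$ with $y$ real.

Let $\nu$ be an outward conormal to the ball at $u$. The real hyperplane $\ker\nu$ is not a complex subspace. So there is a real $y$ such that $w=\partial_\eta\Psi(u,0)y$ satisfies
\[
\nu(w)=0,\qquad \nu(iw)>0 .
\]

Fix $\beta\in\overline\Omega_{r/2}$. For small $\delta>0$, let $D$ be the ball of radius $(|w|+2)\delta$ about $(\beta,u)$. To $(\beta',u')\in D$ we assign the following model. The inner differentials are those of $u'$, deformed with $\eta=i\delta y$. The top leaf carries a top differential and the other leaves carry half-plane differentials, all chosen by \eqref{leaf} to have coordinates $\beta'$. The position of this model is $(\beta',\Psi(u',i\delta y))$, so Definition \ref{sat}(i) holds for small $\delta$.

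Take $\tau_\pm=\pm\sin t'+i\cos t'$, where $t'>0$ is small and independent of $\delta$. If a model in the family has position $(\beta,u)$, then its inner coordinates at the endpoints are
\[
\Psi(u',\tau_\pm\delta y)=u\pm\delta\sin t'\,w-\delta(1-\cos t')\,iw+o(\delta).
\]
For small $\delta$ these lie in the given ball, and hence in $\mathcal G$. By \eqref{leaf} and Lemma \ref{local}(a), the leaf coordinates change by at most $C_0t'+O(\delta)$, so they remain in $\Omega_r$. Thus both endpoints lie in $A$, and $(\beta,u)\in A$. Since $\beta$ was arbitrary, $u\in\mathcal G$.
\end{proof}

We can now prove the main result of this section.

\begin{prop}\label{main}
Let $N$ be $N_1$ or $N_2$, and let $V\subset U$ be non-empty and open. Any saturated set containing $\Omega_{3r/4}\times V$ contains $\Omega_r\times U$.
\end{prop}

\begin{proof}
By Lemma \ref{grow}, $V\subset\mathcal G$. We must show that $\mathcal G=U$.

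Consider a connected open subset of $U$ on which all inner differentials lie in open cells. If $\mathcal G$ met this subset without containing it, then it would contain a small ball there with a boundary point outside $\mathcal G$. This contradicts Lemma \ref{push}. The case of $N_2$ follows.

For $N_1$, use as coordinates on $U$ the sphere $Y$ and the class $[q_R]\in\Th(R)$ of the inner differential on $R$. This differs from the original coordinate on $\Th(R)$ by a translation depending on $Y$. We have shown that $\mathcal G$ contains the product of $V_Y$ with each open cell for which it meets that product.

Suppose that $\mathcal G$ contains one side of a wall $V_Y\times(\text{cell of codimension one})$. At any point of the wall, it contains a ball tangent to the wall. By Lemma \ref{push}, $\mathcal G$ contains the wall, and hence also its other side. The cells of codimension at least two do not disconnect $\Th(R)$. So $\mathcal G$ contains all points outside these cells.

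Let $Z\subset\T(R)$ be the projection of the cells of codimension at least two. They are invariant under real translations, so $Z$ has dimension less than $\dim_\R\T(R)$. It is a countable union of compact nowhere dense sets. We know that $\mathcal G$ contains everything lying over $\T(R)\setminus Z$.

Finally, let $u$ lie over $X\in Z$. By Teichm\"uller's theorem and Baire's theorem, $X$ is the midpoint of a geodesic segment in $\T(R)$ with both endpoints outside $Z$, whose differential $q$ has a simple pole at the root. For $\beta\in\Omega_r$, form a model with $R$ as the top. The sphere carries the standard differential rooted at $p_0$, and the leaves carry half-plane differentials. On $R$ we take the multiple of $q$ that gives the position $(\beta,u)$. This extends to a continuous family with $p(x',i)=x'$.

The chosen segment lies in the \Te disk of this multiple of $q$, so it corresponds to a hyperbolic segment through $i$. Along it $\beta$ and $Y$ are constant, and its endpoints lie over $\T(R)\setminus Z$. Therefore $(\beta,u)\in A$, and $u\in\mathcal G$.
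\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\subsection{Proof of Theorem \ref{thm1}}

For each of the two choices of $B$, take $r$ so small that any two surfaces over the ball $|\beta|\leq2r$ are related by an $e^{\epsilon}$-quasiconformal map that is conformal near the root. Choose one $k$ that satisfies \eqref{tk} for both, and put $\xi_0=18k$.

If $3g-3+n\geq\xi_0$, then $g\geq4k+1$ or $n\geq6k+1$. In the first case use leaves of genus two, and in the second use spheres. In either case $S$ can be pinched to a nodal surface $N_2$. Its clusters correspond to disjoint subsurfaces $S_1,S_2\subset S$, each with one boundary component. The component $R_0$ contains a handle in the first case, and a puncture in the second.

Let $V$ be a small ball with $\overline V\subset U$. Put $W=\Omega_{3r/4}\times V$, fix a plumbing chart $\Pi$ over $\overline W$, and let $C_m=\conv\Pi(W+m)$.

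\medskip
\noindent\textit{Claim 1. There is an $M$ such that $C_m$ is the same set $C$ for all $m\in[M,\infty)^E$.}

\smallskip
\noindent\textit{Proof of claim.} For some $\mu>0$, the compact set $\overline W+[-\mu,\mu]^E$ lies in $\Omega_r\times U$. By Proposition \ref{main}, it lies in the saturated set given by Lemma \ref{transfer}. So there is an $M$ such that $C_{m'}\subset C_m$ whenever $m\in[M,\infty)^E$ and $m'-m\in[-\mu,\mu]^E$. Exchanging $m$ and $m'$, we see that $C_m$ is locally constant on $[M,\infty)^E$. \qed

\medskip
\noindent\textit{Claim 2. If a mapping class $\varphi$ is supported in the complement of $S_1$, or in the complement of $S_2$, then $\varphi(C)=C$.}

\smallskip
\noindent\textit{Proof of claim.} By symmetry, suppose that $\varphi$ is supported in the complement of $S_1$. Let $E'$ consist of the $k+1$ nodes on the sphere of the first cluster. Set $m_e=M$ for $e\notin E'$, and plumb these nodes first. We take $M$ large enough that this partial plumbing is an open embedding.

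The result is a nodal surface of the form $N_1$, in which $R$ is obtained from $R_0$ and the second cluster. The set $W$ becomes $W'=\Omega_{3r/4}\times V'$, where $V'$ is open and relatively compact in $V_Y\times\Th(R)$. The local coordinates at the nodes in $E'$ define a plumbing chart $\Pi'$ for $N_1$. By Claim 1,
\[
C=\conv\Pi'(W'+m')\qquad\text{for all }m'\in[M,\infty)^{E'} .
\]

The class $\varphi$ acts on $L(N_1)$ through its action on $\Th(R)$. Hence $\varphi(\overline{W'})$ is a compact subset of $\Omega_r\times V_Y\times\Th(R)$, and $\varphi\circ\Pi'\circ\varphi^{-1}$ is a plumbing chart over it. Apply Proposition \ref{main} and Lemma \ref{transfer} to $N_1$. For large $m'$ they give
\[
\varphi\big(\Pi'(W'+m')\big)\subset C .
\]
Taking hulls, $\varphi(C)\subset C$. The same holds for $\varphi^{-1}$. \qed

\medskip
The mapping classes in Claim 2 generate a group containing the pure mapping class group. This follows from the standard generating sets; see \cite{Bir,FM}.

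In the first case, take $S_1$ and $S_2$ to be the first and last $2k$ handles. A handle separates them, so each of Lickorish's generators misses one of them. All punctures lie in $R_0$, and they can be pushed along generating loops that each miss $S_1$ or $S_2$. The Birman exact sequence gives the assertion.

In the second case, arrange all the punctures in a row inside one disk, with those of $S_1$ first and those of $S_2$ last. The mapping class group is generated by classes supported outside this disk, half-twists of consecutive punctures, and pushes of the first puncture around the handles. Each of these misses $S_1$ or $S_2$, since a puncture lies between them.

Thus the interior of $C$ is non-empty and invariant under the pure mapping class group. By Lemma \ref{easy}(b), $C=\T(S)$.

We next estimate the diameter of $K_m=\Pi(\overline W+m)$. If $V$ is small enough, then any two points of $\overline W$ are related by $e^\epsilon$-quasiconformal maps of their components that are conformal near the nodes. The remaining discrepancy in the gluing is bounded. It can be absorbed in the plumbing annuli, whose moduli tend to infinity with $m$. Hence $K_m$ has diameter at most $\epsilon/2+o(1)$.

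Fix $m$ so large that this diameter is less than $\epsilon$. By Lemma \ref{easy}(a) and compactness, an arbitrarily small neighborhood of $K_m$ contains a finite set $F$ with $K_m\subset\conv(F)$. This inclusion persists under small changes of $F$. So we can take $F$ of diameter less than $\epsilon$, and $\conv(F)\supset C=\T(S)$. \qed

\subsection{Proof of Theorem \ref{thm2}}

Let $F$ be as in Theorem \ref{thm1}.

(a) If $f$ has convex sublevel sets, then $\{f\leq\max_Ff\}$ is a convex set containing $F$. It is therefore all of $\T(S)$. If $f$ is convex, then it is convex and bounded above on every complete geodesic, and hence is constant.

(b) Every sufficiently large ball centered at $X$ contains $F$, and no ball is the whole space.

(c) Pairs of fixed points of pseudo-Anosov classes are dense among pairs of projective measured foliations. By \cite{GM}, their axes are therefore dense in $\T(S)$. Choose pseudo-Anosov classes $\varphi_1,\dots,\varphi_d$ with disjoint fixed point sets, whose axes pass through the points of a small perturbation of $F$. By \cite{FMo}, suitable powers of them generate a free convex cocompact group.

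Let $C$ be a non-empty closed convex set invariant under this group. Take $X\in C$, and let $\varphi$ be one of the generators. By Minsky's stability theorem \cite{Min}, the segments $[\varphi^{-j}X,\varphi^jX]\subset C$ stay within a bounded distance of the axis of $\varphi$. A subsequence converges to a complete geodesic in $C$ at bounded distance from the axis. This geodesic has the same pair of uniquely ergodic foliations as the axis (see \cite{FMo}), so it equals the axis by \cite{GM}. Hence $C$ contains the perturbation of $F$, and $C=\T(S)$. \qed

\begin{thebibliography}{BCGGM19}

\bibitem[BCGGM19]{BCGGM}
M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky, and M.~M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. \textbf{6} (2019), 196--233.

\bibitem[Bir74]{Bir}
J.~S. Birman, \emph{Braids, links, and mapping class groups}, Ann. of Math. Studies 82, Princeton University Press, 1974.

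\bibitem[DGT18]{DGT}
K.~Dias, S.~Gupta, and M.~Trnkova, \emph{Quadratic differentials, measured foliations and metric graphs on punctured surfaces}, arXiv:1803.09198.

\bibitem[FM12]{FM}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FMo02]{FMo}
B.~Farb and L.~Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002), 91--152.

\bibitem[FBR18]{FBR}
M.~Fortier Bourque and K.~Rafi, \emph{Non-convex balls in the Teichm\"uller metric}, J. Differential Geom. \textbf{110} (2018), 379--412.

\bibitem[GM91]{GM}
F.~P. Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem[GW16]{GW16}
S.~Gupta and M.~Wolf, \emph{Quadratic differentials, half-plane structures, and harmonic maps to trees}, Geom. Funct. Anal. \textbf{26} (2016), 818--853.

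\bibitem[GW19]{GW19}
S.~Gupta and M.~Wolf, \emph{Meromorphic quadratic differentials and measured foliations on a Riemann surface}, Math. Ann. \textbf{373} (2019), 73--118.

\bibitem[Har86]{Har}
J.~L. Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent. Math. \textbf{84} (1986), 157--176.

\bibitem[HK14]{HK}
J.~H. Hubbard and S.~Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. \textbf{98} (2014), 261--313.

\bibitem[LR11]{LR}
A.~Lenzhen and K.~Rafi, \emph{Length of a curve is quasi-convex along a Teichm\"uller geodesic}, J. Differential Geom. \textbf{88} (2011), 267--295.

\bibitem[Loo95]{Loo}
E.~Looijenga, \emph{Cellular decompositions of compactified moduli spaces of pointed curves}, The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995, 369--400.

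\bibitem[Mas75]{Mas75}
H.~Masur, \emph{On a class of geodesics in Teichm\"uller space}, Ann. of Math. \textbf{102} (1975), 205--221.

\bibitem[Mas82]{Mas82}
H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. \textbf{115} (1982), 169--200.

\bibitem[Min96]{Min}
Y.~N. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. \textbf{473} (1996), 121--136.

\bibitem[Str84]{Str}
K.~Strebel, \emph{Quadratic differentials}, Springer-Verlag, 1984.

\bibitem[Vee86]{Vee}
W.~A. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. \textbf{124} (1986), 441--530.

\bibitem[Wol87]{Wol}
S.~A. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. \textbf{25} (1987), 275--296.

\end{thebibliography}

\end{document}
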